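\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Claim}{Claim}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cu}{\mathcal U}
\newcommand{\ca}{\mathcal A}
\newcommand{\cs}{\mathcal S}
\newcommand{\gv}{\operatorname{gv}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Topological invariance of the Godbillon--Vey class]{On the Topological Invariance of the Godbillon--Vey Class for $C^3$ Actions on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

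\begin{abstract}
We show that two $C^3$ actions of a group on the circle have the same Godbillon--Vey class whenever they are conjugate by an orientation preserving homeomorphism. In particular, the Godbillon--Vey number of a $C^3$ foliated circle bundle over a closed surface depends only on the topological conjugacy class of its holonomy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Godbillon--Vey class \cite{GV} is the basic secondary invariant of a codimension one foliation. Its definition uses two derivatives of the holonomy, and Thurston \cite{Th} showed that it can vary continuously. It is an old question, discussed in \cite{Gh87,Gh89}, whether the class is nevertheless preserved by homeomorphisms.

Positive answers are known when the conjugacy has some regularity. Raby \cite{Ra} treated $C^1$ conjugacies, and Hurder and Katok \cite{HK90} treated absolutely continuous ones. Ghys showed that the answer is negative in the larger class of piecewise $C^2$ foliations \cite{Gh87}. His rigidity theorem \cite{Gh93} gives a positive answer for surface group actions of maximal Euler number.

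More recently, Deroin, Kleptsyn and Navas \cite{DKN} suggested separating the locally discrete case from the non-discrete one. For real-analytic actions, the non-discrete case was studied by Eskif and Rebelo \cite{ER}, and a partial classification in the discrete case was obtained in \cite{DKN,AFK,De}.

Here we answer the question for all $C^3$ actions on the circle, with no assumption on the group, on the dynamics or on the regularity of the conjugacy. We do not treat actions that are only $C^2$, nor foliations that are not circle bundles.

Parts of our argument resemble the way Brand\~ao, Palis and Pinheiro \cite{BPP} study attractors of interval maps. They assume no hyperbolicity, and control distortion by bounding the total length of an itinerary. Typical points that reach a fixed interval with such control then fill an open set, and a branch close to the identity is analysed along its chain of fundamental domains. Similar steps appear here, with lengths measured for the two actions at once.

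Several ideas come from earlier work. Localizing the class and changing it by measurable coboundaries are due to Duminy, Heitsch--Hurder and Hurder--Katok (see \cite{HH,HK87}). The blow-up in Lemma~\ref{rigid} is in the spirit of \cite{SS,ER}, and projective structures are obtained from Schwarzian derivatives of contractions in \cite{Gh93,AFK,De}. The new steps are the level curve argument of Proposition~\ref{level} and the counting argument of Proposition~\ref{proj}.

\subsection{Statement of the main results}

Let $S^1=\RR/\ZZ$, let $\rho:\Gamma\to\Diff^3_+(S^1)$ be a homomorphism and put $u_g=\log D\rho(g)$. If $E\subset S^1$ is measurable and invariant, then
$$(b,a)\longmapsto\frac12\int_E\big(u_a\,du_{ba}-u_{ba}\,du_a\big)$$
is a $2$-cocycle on $\Gamma$. We denote its class by $\gv_E(\rho)\in H^2(\Gamma;\RR)$. The \emph{Godbillon--Vey class} of $\rho$ is $\gv(\rho)=\gv_{S^1}(\rho)$. A \emph{conjugacy} from $\rho_1$ to $\rho_2$ is an orientation preserving homeomorphism $h$ with $h\circ\rho_1(g)=\rho_2(g)\circ h$ for all $g$.

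\begin{maintheorem}[Topological invariance]\label{A}
Let $\Gamma$ be any group. If there is a conjugacy between $\rho_1,\rho_2:\Gamma\to\Diff^3_+(S^1)$, then $\gv(\rho_1)=\gv(\rho_2)$.
\end{maintheorem}

By the Bott--Thurston formula \cite{Bo}, the Godbillon--Vey number of a foliated circle bundle over a closed oriented surface $\Sigma$, with holonomy $\rho$, is a universal multiple of $\langle\gv(\rho),[\Sigma]\rangle$. This gives the following.

\begin{maincorollary}
Two $C^3$ foliated circle bundles over a closed oriented surface have the same Godbillon--Vey number whenever there is a conjugacy between their holonomies.
\end{maincorollary}

Let $G_k$ be the $k$-fold cover of $\PSL(2,\RR)$, acting on the $k$-fold cover of $\RR P^1$. We call an action \emph{Fuchsian of degree $k$} if it is $C^3$ conjugate to a homomorphism onto a cocompact lattice of $G_k$.

\begin{maintheorem}\label{C}
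Let $\Gamma$ be finitely generated and let $h$ be a conjugacy between two minimal $C^3$ actions $\rho_1,\rho_2$ of $\Gamma$. If $\gv(\rho_1)\neq0$, then $h$ is a $C^1$ diffeomorphism or both actions are Fuchsian.
\end{maintheorem}

Let $\Omega$ be the set of points near which $h$ is a $C^1$ diffeomorphism. It is open and $\rho_1$-invariant. Both theorems follow from the next one, which says that the class is carried by $\Omega$ outside the Fuchsian case.

\begin{maintheorem}\label{D}
Let $\Gamma$ be finitely generated and let $h$ be a conjugacy between two $C^3$ actions $\rho_1,\rho_2$ of $\Gamma$. If $\gv_{S^1\setminus\Omega}(\rho_1)\neq0$, then both actions are Fuchsian, of the same degree.
\end{maintheorem}

\section{Setting and preliminary facts}

Until the end of Section~\ref{secD}, $\Gamma$ is finitely generated and $\rho_1,\rho_2,h$ are fixed. The two actions have the same kernel, so we may assume that they are faithful. We write $g$ for $\rho_1(g)$ and put
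$$u_g=\log Dg,\qquad v_g=\big(\log D\rho_2(g)\big)\circ h.$$
These are continuous functions of bounded variation. We write $|I|$ for Lebesgue measure and $\|I\|=|h(I)|$. A statement about $g$ on $I$ holds \emph{in the second structure} if it holds for $\rho_2(g)$ on $h(I)$.

Let $Ng=D^2g/Dg$ and $Sg=D(Ng)-\frac12(Ng)^2$. Then
\begin{equation}\label{chain}
N(gk)=(Ng\circ k)\,Dk+Nk,\qquad S(gk)=(Sg\circ k)\,(Dk)^2+Sk.
\end{equation}

Every class in $H_2(\Gamma;\ZZ)$ is represented by a closed oriented surface with a one-vertex triangulation whose oriented edges are labelled by elements of $\Gamma$. Opposite orientations of an edge carry inverse labels, and $cba=\id$ for the successive labels $a,b,c$ of a triangle. We mark a first corner in each triangle and attach to its three corners the elements $g_0=\id$, $g_1=a$, $g_2=ba$. Fix such a surface, and a finite symmetric generating set $\cs$ that contains all the labels.

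Let $\alpha$ be a cocycle of bounded functions and $\beta$ a cocycle of finite signed measures. That is, $\alpha_{gk}=\alpha_g\circ k+\alpha_k$ and $\beta_{gk}=k^*\beta_g+\beta_k$. For an invariant set $E$, define
\begin{equation}\label{pair}
\begin{split}
\langle\alpha,\beta\rangle_E&=\sum_{\text{triangles}}\int_E\tfrac12\big(\alpha_{g_1}\beta_{g_2}-\alpha_{g_2}\beta_{g_1}\big)\\
&=\sum_{\text{triangles}}\ \sum_{j\in\ZZ/3}\int_E\tfrac12\big(\alpha_{g_j}+\alpha_{g_{j+1}}\big)\big(\beta_{g_{j+1}}-\beta_{g_j}\big).
\end{split}
\end{equation}
The values of $\gv_E(\rho_1)$ and $\gv_{h(E)}(\rho_2)$ on our surface are $\langle u,du\rangle_E$ and $\langle v,dv\rangle_E$. The definition, and the next lemma, make sense for any measurable action of $\Gamma$ on a space $E$.

\begin{Lemma}\label{cob}
Let $F:E\to\RR$ be measurable and suppose that $\delta F_g:=F\circ g-F$ is bounded for each $g$. Then $\langle\delta F,\beta\rangle_E=0$.
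\end{Lemma}

\begin{proof}
Suppose first that $F$ is bounded. In the second line of \eqref{pair} we may replace $\delta F_{g_j}$ by $F\circ g_j$. After a change of variables, a side labelled $e$ contributes $\int_E\frac12(F+F\circ e)\beta_e$. Since $e^*\beta_{e^{-1}}=-\beta_e$, the two sides along each edge cancel. In general, truncate $F$. This does not increase $|\delta F_g|$, so dominated convergence applies.
\end{proof}

\begin{Lemma}\label{sym}
If $E\subset S^1$ is open and invariant, then $\langle u,dv\rangle_E=\langle v,du\rangle_E$.
\end{Lemma}

\begin{proof}
The difference of the two sides is $\int_EdP$, where $P=\sum\frac12(u_{g_1}v_{g_2}-u_{g_2}v_{g_1})$ and the sum is over the triangles. It vanishes if $E=S^1$. Otherwise, it is enough to show that $\sum_{I\in\mathcal O}(P(I^+)-P(I^-))=0$ for each orbit $\mathcal O$ of components of $E$, where $I^\pm$ are the endpoints of $I$.

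On the countable set $\mathcal O$, consider the cocycles
$$u^\pm_g(I)=u_g(I^\pm),\qquad\alpha^\pm_g(I)=u^\pm_g(I)-\log\frac{|gI|}{|I|}.$$
Define $v^\pm$ and $\beta^\pm$ in the same way from $v$ and $\|\cdot\|$. By the mean value theorem, $|\alpha^\pm_g(I)|$ is at most the variation of $u_g$ on $I$. So $\alpha^\pm_g$ is summable, and so is $\beta^\pm_g$. We regard summable functions as measures on $\mathcal O$; the pairing of two summable cocycles is antisymmetric. By Lemma~\ref{cob}, our sum equals
$$\langle u^-,\beta^+-\beta^-\rangle_{\mathcal O}-\langle v^+,\alpha^+-\alpha^-\rangle_{\mathcal O}=\langle\alpha^+,\beta^+\rangle_{\mathcal O}-\langle\alpha^-,\beta^-\rangle_{\mathcal O}.$$

On the stabilizer of a component $I$, the cocycles $\alpha^+$ and $\beta^+$ are the homomorphisms $g\mapsto u_g(I^+)$ and $g\mapsto v_g(I^+)$. These are linearly dependent. Otherwise some $g$ would satisfy $u_g(I^+)<0<v_g(I^+)$, and $I^+$ would be both attracting and repelling for $g$. So a non-trivial combination of $\alpha^+$ and $\beta^+$ vanishes on the stabilizer, and is therefore a coboundary on $\mathcal O$. Lemma~\ref{cob} and antisymmetry give $\langle\alpha^+,\beta^+\rangle_{\mathcal O}=0$. The other term vanishes for the same reason.
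\end{proof}

\begin{Corollary}\label{omega}
$\langle u,du\rangle_\Omega=\langle v,dv\rangle_\Omega$.
\end{Corollary}

\begin{proof}
On $\Omega$ we have $v-u=\delta(\log Dh)$. Lemmas~\ref{cob} and~\ref{sym} give $\langle u,du\rangle_\Omega=\langle v,du\rangle_\Omega=\langle u,dv\rangle_\Omega=\langle v,dv\rangle_\Omega$.
\end{proof}

For a word $w=s_n\cdots s_1$ in $\cs$, put $w_0=\id$ and $w_i=s_i\cdots s_1$. Given $g\in\Gamma$ and an interval $I$, let
$$L(g,I)=\inf\Big\{\sum_{i=0}^n\big(|w_iI|+\|w_iI\|\big)\ ;\ w=s_n\cdots s_1\text{ represents }g\Big\}.$$
This quantity is monotone in $I$, and it satisfies
$$L(g^{-1},gI)=L(g,I),\qquad L(gk,I)\le L(k,I)+L(g,kI).$$
We use the classical distortion estimates in the following form.

\begin{Lemma}\label{dist}
Let $w$ be a word, $\sigma_1=\sum_i|w_iI|$ and $\sigma_2=\sum_i|w_iI|^2$. If $\sigma_1\le K$, then on $I$ we have
$$\frac{\max Dw}{\min Dw}\le e^{C\sigma_1},\qquad|Nw|\le C_K\frac{\sigma_1}{|I|},\qquad|Sw|\le C_K\frac{\sigma_2}{|I|^2}.$$
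For fixed $I$ and $K$, the functions $Sw$ are equicontinuous on $I$. The same holds in the second structure.
\end{Lemma}

\begin{proof}
The first bound holds because $\log Ds$ is Lipschitz for $s\in\cs$. It gives $Dw_i\le e^{CK}|w_iI|/|I|$. The rest follows from $Nw=\sum(Ns_{i+1}\circ w_i)Dw_i$ and $Sw=\sum(Ss_{i+1}\circ w_i)(Dw_i)^2$.
\end{proof}

\section{Level curves}

The main result in this section is Proposition~\ref{level}. If the class does not vanish, it produces, at every small scale, a long itinerary of intervals of comparable lengths along which a definite nonlinearity builds up.

\begin{Proposition}\label{level}
Let $E$ be measurable and invariant, with $\langle u,du\rangle_E\neq0$. There are $\ell,c,C>0$ with the following property. For every small $r>0$, the set of left endpoints $x\in E$ of intervals $I$ that satisfy the conditions below has measure at least $c$.
\begin{enumerate}
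\item $I=\psi(B)$ for some interval $B$ and some $\psi\in\Gamma$, with $|B|\ge\ell$ and $L(\psi,B)\le3$.
\item There are $n\le1/r$ and $k_0=\id,k_1,\dots,k_n\in\Gamma$ such that each $k_{i+1}k_i^{-1}$ is a product of at most two generators, $r/C\le|k_iI|\le Cr$ for all $i$, and $\sum_i\|k_iI\|\le1$.
\item $|Nk_n|\ge c/r$ on $I$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\ell$ and $\varepsilon$ be small numbers, to be fixed at the end, and let $r\ll\ell,\varepsilon$. Constants written $C$ or $O(\cdot)$ do not depend on $\ell,\varepsilon,r$.

Let $\kappa(I)$ be the infimum of $\sum_{i<m}(|w_iI|+\|w_iI\|)$ over all words of any length $m\ge0$ with $|w_mI|\ge\ell$, where $\inf\emptyset=\infty$. Put $\chi=\max\{0,1-\kappa\}$. Then $\chi(I)=1$ if $|I|\ge\ell$, and condition (1) holds if $\chi(I)>0$. Prefixing a generator to a word shows that
\begin{equation}\label{lip}
|\chi(gI)-\chi(I)|\le C\big(|I|+\|I\|\big)\qquad(g\in\cs).
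\end{equation}
Let $\theta(I)=1$ if $|I|>r$ and $\theta(I)=0$ otherwise. We write $I=[x,x+t]$, and note that $\int_{S^1}\|[x,x+t]\|\,dx=t$.

Let $Z$ be the set of pairs $z=(\tau,I)$ such that $\tau$ is a triangle, $x\in E$, and the three numbers $\theta(g_jI)$ are not all equal. For such a pair, $r/C\le|g_jI|\le Cr$. We give $Z$ the measure $\mu=dx\,dt/t$. Then $\mu(Z)\le C$ and $\int_Z\|I\|\,d\mu\le Cr$.

Going around $\tau$, there is exactly one side along which $\theta$ increases, the \emph{entrance}, and one along which it decreases, the \emph{exit}. Give each side the mean of the values $Ng_j(x)$ at its two ends. Let $\nu(z)$ be the value of the exit minus that of the entrance. Then $|\nu|\le C$.

\begin{Claim}
$\langle u,du\rangle_E=\int_Z\chi\,\nu\,d\mu+O(\ell)$.
\end{Claim}

\begin{proof}[Proof of the Claim]
For $g\in\cs$ we have
$$\int\big(\theta(gI)-\theta(I)\big)\frac{dt}t=u_g(x)+O(r).$$
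Consider the bounded function $F(x)=\int(1-\chi(I))\,\theta(I)\,dt/t$. For fixed $x$ we have $d\log|gI|=(1+O(t))\,dt/t$, and $\chi(I)=\chi(gI)=1$ for $t\ge C\ell$. So \eqref{lip} gives
$$F(gx)-F(x)=\int\big(1-\chi(I)\big)\big(\theta(gI)-\theta(I)\big)\frac{dt}t+O\Big(\int_0^{C\ell}\big(t+\|I\|\big)\frac{dt}t\Big).$$
The last term is $O(\ell)$ in $L^1(dx)$. Hence, up to an error that is $O(\ell)$ in $L^1(dx)$,
$$u_g(x)-\delta F_g(x)=\int\chi(I)\big(\theta(gI)-\theta(I)\big)\frac{dt}t.$$
By Lemma~\ref{cob}, $\langle u,du\rangle_E=\langle u-\delta F,du\rangle_E$. Insert the last formula in \eqref{pair}, with $du_g=Ng\,dx$. The factor that multiplies $\chi(I)$ is
$$\sum_{j\in\ZZ/3}\tfrac12\big(\theta(g_jI)+\theta(g_{j+1}I)\big)\big(Ng_{j+1}(x)-Ng_j(x)\big).$$
This is zero outside $Z$. On $Z$, one corner has a value of $\theta$ different from the other two. Whether that value is $0$ or $1$, the sum equals $\nu(z)$.
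\end{proof}

The exit of $\tau$ is glued to a side of a triangle $\tau'$, with the opposite orientation. Place at the ends of that side the same two intervals. This determines an interval $I'$ at the first corner of $\tau'$, and the side is the entrance of $(\tau',I')$. So $\Phi(\tau,I)=(\tau',I')$ defines a bijection of $Z$, whose orbits follow the level curves of $\theta$.

Let $n=\lfloor\varepsilon/r\rfloor$. For $i\le n$, the interval of $\Phi^i(z)$ is $k_iI$, where each $k_{i+1}k_i^{-1}$ is a product of at most two generators. All these intervals have length comparable to $r$, so their total length is $O(\varepsilon)$. By Lemma~\ref{dist}, on $I$ the derivative $Dk_i$ is comparable to $1$ and has distortion $1+O(\varepsilon)$. Moreover, $|Nk_n|\le Cn$ and $|Sk_n|\le Cn$ on $I$.

\begin{Claim}
Put $Y(z)=\sum_{i\le n}\|k_iI\|$. Then $\int_ZY\,d\mu=O(\varepsilon)$, and
$$\int_Z\chi\,\nu\,d\mu=\int_Z\chi(I)\,\frac{Nk_n(x)}n\,d\mu+O\Big(\varepsilon+\frac1n\Big).$$
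\end{Claim}

\begin{proof}[Proof of the Claim]
The Jacobian of $\Phi^i$ with respect to $\mu$ is
$$Dk_i(x)\,\frac{Dk_i(x+t)\,|I|}{|k_iI|}=Dk_i(x)\big(1+O(\varepsilon)\big).$$
It is bounded below, so $\int Y\,d\mu\le Cn\int\|I\|\,d\mu=O(\varepsilon)$. By \eqref{lip}, $\chi(k_iI)=\chi(I)+O(\varepsilon+Y)$. Changing variables by $\Phi^i$ and averaging over $i<n$, we get
$$\int_Z\chi\,\nu\,d\mu=\int_Z\chi(I)\,\frac1n\sum_{i<n}\nu(\Phi^iz)\,Dk_i(x)\,d\mu+O(\varepsilon).$$
By \eqref{chain}, $\nu(\Phi^iz)Dk_i(x)$ is the exit value minus the entrance value of the $i$-th triangle, when its corners are given the values $N(g_jk_i)(x)$. Each exit is the next entrance, so the sum telescopes to $Nk_n(x)+O(1)$.
\end{proof}

Let $G=|\langle u,du\rangle_E|$. Recall that $|Nk_n(x)|/n\le C$ and $\mu(Z)\le C$, and note that $\mu\{Y>1\}=O(\varepsilon)$. By the two claims, there is $c_1>0$, depending only on $G$ and $C$, with the following property. If $\ell$ and $\varepsilon$ are small enough, the set of $z$ with
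$$\chi(I)>0,\qquad Y(z)\le1,\qquad|Nk_n(x)|\ge c_1n$$
has $\mu$-measure at least $c_1$ for every small $r$. As $t\in[r/C,Cr]$ on $Z$, the corresponding points $x$ form a set of measure bounded below.

Finally, $|D(Nk_n)|\le|Sk_n|+\frac12(Nk_n)^2\le Cn^2$, so the oscillation of $Nk_n$ on $I$ is at most $C\varepsilon n$. Taking $\varepsilon<c_1/(2C)$, we obtain (3).
\end{proof}

A \emph{minimal open set} is a non-empty open invariant set in which every orbit is dense. It is contained in every open invariant set that it meets. So distinct minimal open sets are disjoint, and each one is either contained in $\Omega$ or disjoint from it.

\begin{Corollary}\label{local}
If $\langle u,du\rangle_{S^1\setminus\Omega}\ne0$, there is a minimal open set $\cu$, disjoint from $\Omega$, with $\langle u,du\rangle_\cu\ne0$.
\end{Corollary}

\begin{proof}
There are only countably many minimal open sets. So it suffices to show that $\langle u,du\rangle_E=0$, where $E$ is the complement of the union of $\Omega$ and all of them. Suppose not, and apply Proposition~\ref{level} to $E$.

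Divide the circle into arcs of length at most $\ell/2$. Each interval $B$ in (1) contains one of them. So there are an arc $B_0$ and a set $E_0\subset E$ of positive measure with the following property: each $x\in E_0$ is the endpoint of arbitrarily short intervals $I=\psi(B)$ as in (1), with $B\supset B_0$.

The closed invariant set $F=\bigcap_{b\in B_0}\overline{\Gamma b}$ contains $E_0$. Take a density point $x\in E_0$ of $E_0$. By Lemma~\ref{dist}, along the intervals above,
$$|B_0\setminus(E\cap F)|\le C\,\frac{|I\setminus E_0|}{|I|}\longrightarrow0.$$
So $E\cap F$ has full measure in $B_0$. In particular $F\supset B_0$, and hence $\Gamma\cdot\inte B_0$ is a minimal open set. It meets $E$, which is a contradiction.
\end{proof}

Given a compact interval $U$, a \emph{$(K,r)$-chart} is an element $\psi\in\Gamma$ such that
$$L(\psi,U)\le K\qquad\text{and}\qquad r/K\le|\psi U|\le Kr.$$
The $3$-jet of $\psi$ at a point $p$ is understood to include the value $\psi(p)$. For $p\in U$ we consider the following condition.
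\begin{itemize}
\item[(A)] There is $K$ such that, for every small $r$, there is a family $\ca_r$ of at least $1/(Kr)$ $(K,r)$-charts, with pairwise distinct $3$-jets at $p$, and with $|S\psi(p)-S\tilde\psi(p)|\le Kr$ for all $\psi,\tilde\psi\in\ca_r$.
\end{itemize}

\begin{Lemma}\label{charts}
Let $\cu$ be a minimal open set with $\langle u,du\rangle_\cu\neq0$. There are compact intervals $U\subset\cu$ and $U_0\subset\inte U$ with the following properties.
\begin{enumerate}
\item There are $f_0,f_1\in\Gamma$ that map $U$ onto disjoint subintervals of $\inte U_0$, and have derivative less than $1/2$ on $U$ in both structures.
\item Condition \emph{(A)} holds for every $p\in U$, with families such that
\begin{equation}\label{sep}
|N\psi(p)-N\tilde\psi(p)|\ge r\quad\text{for distinct }\psi,\tilde\psi\in\ca_r.
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply Proposition~\ref{level} to $E=\cu$. Since the measure of the endpoints is at least $c$, we can choose $x$ in a compact subset of $\cu$ that does not depend on $r$. For small $r$, the intervals $I$ and $B$ then lie in $\cu$.

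Divide the circle into arcs of length at most $\ell/2$. By minimality, there is a compact interval $U\subset\cu$ that can be mapped into each of those arcs that lie in $\cu$. Fix one element of $\Gamma$ doing so for each arc, and choose any non-degenerate compact interval $U_0\subset\inte U$. For each $r$, one of these elements, say $e$, satisfies $eU\subset B$. The maps $\psi_i=k_i\psi e$, $0\le i\le n$, are $(K,r)$-charts for some $K$ independent of $r$.

Along a sequence $r\to0$, the intervals $\psi_0U$ shrink to a point of $\cu$. Two fixed elements of $\Gamma$ send this point to distinct points of $\inte U_0$. Composing them with $\psi_0$, for small $r$, gives (1) by Lemma~\ref{dist}.

On $U$, the derivative $D\psi_0$ is comparable to $r$. On $I$, we have $|Sk_i|\le C/r$ by Lemma~\ref{dist}. So \eqref{chain} gives $|S\psi_i-S\psi_0|\le Cr$ and $|N\psi_{i+1}-N\psi_i|\le Cr$ on $U$. By item (3) of Proposition~\ref{level}, $|N\psi_n(p)-N\psi_0(p)|$ is bounded below independently of $r$. We can therefore select a number of indices, bounded below by a constant times $1/r$, for which \eqref{sep} holds. Enlarging $K$, we get (2).
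\end{proof}

\section{Counting charts}

In this section $\cu$ is a minimal open set, $U\subset\cu$ and $U_0\subset\inte U$ are compact intervals, and $p\in U_0$. We shall play condition (A) against the following one.
\begin{itemize}
\item[(R)] For each $K$ there is $\eta>0$ such that, if $L(\gamma,U_0)\le K$ and $|\gamma-\id|\le\eta$ on $U_0$, then $\gamma$ has the $3$-jet of the identity at $p$.
\end{itemize}

\begin{Lemma}\label{rigid}
Suppose that $\cu\cap\Omega=\emptyset$, and that $f_0,f_1$ are as in Lemma~\ref{charts}. Then \emph{(R)} holds for some $p\in U_0$.
\end{Lemma}

\begin{proof}
The compositions $\varphi$ of $f_0$ and $f_1$ define a Cantor set $\Lambda\subset\inte U_0$. They contract geometrically in both structures, so $L(\varphi,U)$ is uniformly bounded. We show that, for small $\eta$, every $\gamma$ as in (R) fixes $\Lambda$ pointwise. Since $\Lambda$ is perfect, (R) then holds at each $p\in\Lambda$, by Rolle's theorem.

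Suppose, to the contrary, that $\gamma_n\to\id$ uniformly on $U_0$, that $L(\gamma_n,U_0)\le K$, and that $d_n=|\gamma_n(p_n)-p_n|>0$ for some $p_n\in\Lambda$. By Lemma~\ref{dist}, the derivatives of $\gamma_n$ converge uniformly to $1$ on $U_0$, in both structures. Let $\varepsilon_n\to0$ be an upper bound for $d_n$ and for the distance from these derivatives to $1$. Choose a composition $\varphi_n$ such that $V_n=\varphi_n(U)$ contains $p_n$ and has length comparable to $d_n/\sqrt{\varepsilon_n}$.

On $V_n$, the displacement of $\gamma_n$ is $d_n(1+O(\sqrt{\varepsilon_n}))$. So $V_n$ is covered by a chain of consecutive fundamental domains of $\gamma_n$, whose number is comparable to $\varepsilon_n^{-1/2}$. In each of the two structures, all these domains have the same length up to a factor $1+O(\sqrt{\varepsilon_n})$. Hence $h:V_n\to h(V_n)$, rescaled affinely to a self-map of $[0,1]$, converges uniformly to the identity.

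Rescale $\varphi_n|_U$ and $\rho_2(\varphi_n)|_{h(U)}$ affinely so that their images are $[0,1]$. By Lemma~\ref{dist}, along a subsequence they converge to $C^1$ diffeomorphisms $X$ and $Y$. The conjugacy equation gives $Y\circ h=X$. So $\inte U\subset\Omega$, a contradiction.
\end{proof}

The rest of this section concerns a single action. It remains valid if the terms $\|w_iI\|$ are dropped from the definition of $L$.

\begin{Lemma}\label{count}
Assume \emph{(R)}. For each $K$ there is $m$ such that, for every small $r$, the $(K,r)$-charts whose images $\psi U$ meet a given arc of length $r$ have at most $m$ distinct $3$-jets at $p$. In particular, all the $(K,r)$-charts together have at most $2m/r$ distinct $3$-jets at $p$.
\end{Lemma}

\begin{proof}
Rescale the target by $1/r$, with origin in the given arc. By Lemma~\ref{dist}, the charts in question become uniformly bounded and uniformly bi-Lipschitz on $U$. For any $\eta'>0$, they can be divided into a number of classes depending only on $K$ and $\eta'$, so that $|\psi-\tilde\psi|\le\eta'r$ on $U$ within each class.

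If $\eta'$ is small, two charts in one class satisfy $\psi(U_0)\subset\tilde\psi(U)$. Then $\gamma=\tilde\psi^{-1}\psi$ satisfies $L(\gamma,U_0)\le2K$, and $|\gamma-\id|\le C\eta'$ on $U_0$. By (R), the two charts have the same $3$-jet at $p$.
\end{proof}

An \emph{invariant projective structure} on $\cu$ is a continuous function $q:\cu\to\RR$ such that $Sg+(q\circ g)(Dg)^2=q$ for all $g\in\Gamma$.

\begin{Proposition}\label{proj}
If \emph{(A)} and \emph{(R)} hold, there is an invariant projective structure on $\cu$.
\end{Proposition}

\begin{proof}
Suppose there is none. We will construct more charts than Lemma~\ref{count} allows.

Let $K$ be given by (A), and let $m$ be the corresponding constant of Lemma~\ref{count}. Let $\mathcal Q$ be the closure in $C^0(U)$ of the functions $S\psi$ with $L(\psi,U)\le K$. It is compact by Lemma~\ref{dist}. For $q\in\mathcal Q$ and $y,gy\in U$, put
$$\Delta(q,g,y)=Sg(y)+q(gy)\,Dg(y)^2-q(y).$$

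\begin{Claim}\label{finite}
There are a finite set $\mathcal B\subset\Gamma$ and $\eta>0$ with the following property. For each $(q,y)\in\mathcal Q\times U$, some $g\in\mathcal B$ maps the $\eta$-neighborhood of $y$ into $U$ and satisfies $|\Delta(q,g,y)|\ge\eta$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Fix $q$. Suppose that $\Delta(q,g,y)=0$ whenever $y,gy\in\inte U$. Then we can extend $q|_{\inte U}$ to $\cu$ by the formula $q(x)=Sg(x)+q(gx)Dg(x)^2$, where $gx\in\inte U$. This would be an invariant projective structure.

So there are $a\in\Gamma$ and a non-empty open set $O\subset\inte U$ such that $aO\subset\inte U$ and $\Delta(q,a,\cdot)\neq0$ on $O$. Given $y\in U$, choose $b\in\Gamma$ with $by\in O$. By \eqref{chain},
$$\Delta(q,ab,y)-\Delta(q,b,y)=\Delta(q,a,by)\,Db(y)^2\neq0.$$
Hence $\Delta(q,g,y)\ne0$ for $g=b$ or $g=ab$, and in both cases $gy\in\inte U$. These conditions are open in $(q,y)$, so the Claim follows by compactness.
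\end{proof}

Let $R$ be large, and let $T$ be a much larger integer. No constant below depends on $R$ or $T$. Put $r_n=R^{-n}$ and
$$A_n=\bigcup_{\psi\in\ca_{r_n}}\psi(U_0),\qquad10T<n\le11T.$$
By Lemma~\ref{count}, each point lies in $\psi(U)$ for at most $m$ charts $\psi\in\ca_{r_n}$. So $|A_n|\ge c$ for some $c>0$. By the Cauchy--Schwarz inequality, $\sum_{n,n'}|A_n\cap A_{n'}|\ge c^2T^2$. Thus we can fix $n$ such that
\begin{equation}\label{cs}
\sum_{10T<n'<n}|A_n\cap A_{n'}|\ge\tfrac12(c^2T-1).
\end{equation}

For $10T<n'<n$, let $\mathcal P_{n'}$ be the set of $\psi\in\ca_{r_n}$ such that $\psi(U_0)$ meets $A_{n'}$. Then
\begin{equation}\label{card}
\#\mathcal P_{n'}\ge\frac{|A_n\cap A_{n'}|}{Kr_n}.
\end{equation}
Put $s=r_n/r_{n'}$, so that $R^{-T}\le s\le R^{-1}$.

Given $\psi\in\mathcal P_{n'}$, choose $\Psi\in\ca_{r_{n'}}$ such that $\Psi(U_0)$ meets $\psi(U_0)$. As $R$ is large, $\psi(U)\subset\Psi(U)$. The element $\varphi=\Psi^{-1}\psi$ maps $U$ into $U$, satisfies $L(\varphi,U)\le2K$, and has derivative comparable to $s$ on $U$. Let $g\in\mathcal B$ be given by Claim~\ref{finite} for $(q,y)=(S\Psi,\varphi(p))$. Again because $R$ is large, $g\varphi(U)\subset U$. Define
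$$\psi^*=\Psi\,g\,\varphi=\Psi g\Psi^{-1}\psi.$$
This is a $(K',r_n)$-chart, for a constant $K'$. We now count the $3$-jets at $p$ of the charts $\psi^*$.

\emph{Different values of $n'$ give different jets.} By \eqref{chain},
$$S\psi^*(p)-S\psi(p)=\Delta\big(S\Psi,g,\varphi(p)\big)\,D\varphi(p)^2.$$
The modulus of this number lies between $s^2/C_1$ and $C_1s^2$, for a constant $C_1$. By (A), the numbers $S\psi(p)$, $\psi\in\ca_{r_n}$, are all within $Kr_n$ of a single number $q_0$. Since $r_n\le R^{-10T}$ and $s^2\ge R^{-2T}$, we get
$$\frac{s^2}{2C_1}\le|S\psi^*(p)-q_0|\le2C_1s^2.$$
If $R>2C_1$, these ranges are disjoint for different $n'$.

\emph{For fixed $n'$, each jet arises from at most $m\,\#\mathcal B$ charts $\psi$.} Indeed, $\psi^*(p)\in\Psi(U)$, so the jet leaves at most $m$ choices for $\Psi$. Once $\Psi$ and $g$ are chosen, it determines the jet of $\psi=\Psi g^{-1}\Psi^{-1}\psi^*$ at $p$, and hence $\psi$.

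By \eqref{cs} and \eqref{card}, the $(K',r_n)$-charts therefore have at least
$$\frac{c^2T-1}{2Km\,\#\mathcal B}\cdot\frac1{r_n}$$
distinct $3$-jets at $p$. For large $T$ this contradicts Lemma~\ref{count}.
\end{proof}

\section{Projective actions: proof of Theorem~\ref{D}}\label{secD}

\begin{Lemma}\label{develop}
Let $\cu$ be a minimal open set with an invariant projective structure $q$. Suppose that some $f\in\Gamma$ has a fixed point in $\cu$ with multiplier different from $1$. Then one of the following holds.
\begin{enumerate}
\item There is a continuous function $\omega:\cu\to\RR$ with $Ng+(\omega\circ g)Dg=\omega$ for all $g\in\Gamma$. If moreover $\cu=S^1$, then $\Gamma$ is solvable.
\item $\cu=S^1$, and the action is $C^3$ conjugate to that of a subgroup of some $G_k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\cu\ne S^1$, let $J$ be the component of $\cu$ that contains the fixed point, and let $\Gamma_0$ be its stabilizer. If $\cu=S^1$, let $J=\RR$ be the universal cover, and let $\Gamma_0$ be the group of all lifts of elements of $\Gamma$. In both cases $\Gamma_0$ acts minimally on $J$.

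Solving $S\mathcal D=q$ gives an increasing $C^3$ embedding $\mathcal D$ of $J$ into the universal cover $\widetilde P$ of $\RR P^1$. It conjugates $\Gamma_0$ to a subgroup of the universal cover of $\PSL(2,\RR)$.

Suppose that $\mathcal D(J)$ has an endpoint in $\widetilde P$. This point and its translates by the center are fixed by $\Gamma_0$. By minimality, $\mathcal D(J)$ lies between two consecutive translates. So $\Gamma_0$ acts by affine maps in a suitable projective coordinate on $J$. Let $\omega$ be the nonlinearity of this coordinate, transported by $\Gamma$ to the other components of $\cu$. This gives (1).

Suppose now that $\mathcal D(J)=\widetilde P$. Then $f$, or a lift of it, has infinitely many fixed points in $J$ with the same multiplier, which is different from $1$. A $C^1$ circle diffeomorphism has only finitely many such points, so $\cu=S^1$. The deck transformation of $\RR$ corresponds to an element $A$ that commutes with $\Gamma_0$. Its projection to $\PSL(2,\RR)$ commutes with a hyperbolic element, so it is trivial or hyperbolic. If it were hyperbolic, its fixed points would lift to a discrete $\Gamma_0$-invariant set, against minimality. So $A$ is central, and this gives (2).
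\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Choose the surface so that $\langle u,du\rangle_{S^1\setminus\Omega}\ne0$, and let $\cu$ be given by Corollary~\ref{local}. By Lemmas~\ref{charts} and~\ref{rigid}, conditions (A) and (R) hold for some $U,U_0,p$, with families that satisfy \eqref{sep}. By Proposition~\ref{proj}, there is an invariant projective structure on $\cu$. We apply Lemma~\ref{develop} with $f=f_0$.

\begin{Claim}
Case \emph{(1)} of Lemma~\ref{develop} does not occur.
\end{Claim}

\begin{proof}[Proof of the Claim]
Let $\mathcal K\subset\cu$ be compact. The intervals $\psi U$, $\psi\in\ca_r$, lie in $\cu$, have length at least $r/K$, and overlap at most $m$ times. So at most $Km|\cu\setminus\mathcal K|/r$ of them miss $\mathcal K$. Fix $\mathcal K$ so large that at least $1/(2Kr)$ of them meet it.

For small $r$, these intervals lie in a fixed compact subset of $\cu$, where $\omega$ is bounded. For the corresponding charts,
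$$N\psi(p)=\omega(p)-\omega(\psi(p))\,D\psi(p)=\omega(p)+O(r).$$
By \eqref{sep}, their number is bounded independently of $r$. This is a contradiction.
\end{proof}

So $\cu=S^1$, and $\rho_1$ identifies $\Gamma$ with a subgroup of some $G_k$, up to $C^3$ conjugacy.

\begin{Claim}
This subgroup is a cocompact lattice.
\end{Claim}

\begin{proof}[Proof of the Claim]
Suppose that it is not discrete. Then there are distinct elements $\gamma_1,\gamma_2,\ldots\in\Gamma$ for which $|\log D\gamma_j|$ and $|N\gamma_j|$ are uniformly bounded. Hence $|N(\gamma_j\psi)(p)-N\psi(p)|\le C_2r$ for all $j$ and all $\psi\in\ca_r$. By \eqref{sep}, there is a subfamily of at least $c/r$ charts whose values $N\psi(p)$ are more than $2C_2r$ apart, with $c>0$ independent of $r$.

Fix $T$, and consider the elements $\gamma_j\psi$ with $j\le T$ and $\psi$ in this subfamily. They have pairwise distinct $2$-jets at $p$. For different $\psi$, this follows from the values of the nonlinearity. For the same $\psi$, it holds because an element of $G_k$ is determined by its $2$-jet at any point.

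As $r\to0$, we have $L(\gamma_j,\psi U)\to0$ uniformly for $j\le T$. So for small $r$ these elements are $(K',r)$-charts, with $K'$ independent of $T$. There are at least $cT/r$ of them, which contradicts Lemma~\ref{count} when $T$ is large.

Thus $\Gamma$ is discrete. If it were not cocompact, it would be a finite extension of a virtually free group, and $H^2(\Gamma;\RR)$ would vanish. This is impossible, since $\langle u,du\rangle_{S^1}\neq0$.
\end{proof}

It remains to study $\rho_2$. We verify (R) and (A) for this action, on the intervals $h(U)$ and $h(U_0)$, with $L$ computed from the lengths $\|\cdot\|$ alone.

An element that is $C^0$ close to the identity on $h(U_0)$ under $\rho_2$ is $C^0$ close to the identity on $U_0$ under $\rho_1$. It is then close to the identity in $G_k$, and so it is trivial. Thus (R) holds at every point of $h(U_0)$. We choose a point $p'\in h(U_0)$ with trivial stabilizer. This is possible because each non-trivial element has finitely many fixed points.

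\begin{Claim}
Condition \emph{(A)} holds for $\rho_2$ at $p'$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Like every cocompact lattice of $G_k$, the group $\Gamma$ has a finite index subgroup $\Gamma_1$ isomorphic to the fundamental group of a closed orientable surface. Lifting a one-vertex triangulation of that surface, we get a triangulated plane with vertex set $\Gamma_1$. Its edges join $\gamma$ to $a\gamma$, with $a$ in a finite set. The sizes $\|\gamma U\|$ of adjacent vertices are comparable.

Let $f\in\Gamma_1$ be a positive power of $f_0$. Join the vertices $f^n$, $n\in\ZZ$, by a periodic edge path. Toward $n=-\infty$ the sizes along this path are bounded below, because $f^nU\supset U$. Toward $n=+\infty$ they decrease geometrically, and $L(\gamma,U)$ stays bounded.

For small $r$, put $\theta(\gamma)=1$ if $\|\gamma U\|>r$, and $\theta(\gamma)=0$ otherwise. In each triangle where $\theta$ is not constant, join the midpoints of the two sides along which it changes. These segments form disjoint simple curves, each of which is closed or bi-infinite. Our path crosses their union an odd number of times. It goes to infinity in both directions, so it crosses each closed curve an even number of times. Hence it crosses a bi-infinite curve, next to a vertex $\gamma_0$ of size comparable to $r$ with $L(\gamma_0,U)$ bounded.

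Follow this curve through $\lfloor1/r\rfloor$ triangles. They have at least $c/r$ distinct vertices $\gamma$, all of size comparable to $r$. Each one can be written as $\gamma=w\gamma_0$, where $w$ is a word of length $O(1/r)$ along which all the images of $\gamma_0U$ have size comparable to $r$. So these vertices are $(K,r)$-charts, for some $K$ independent of $r$. By Lemma~\ref{dist} and \eqref{chain}, their Schwarzian derivatives in the second structure differ from that of $\gamma_0$ by $O(r)$. They take distinct values at $p'$.
\end{proof}

By Proposition~\ref{proj}, $\rho_2$ has an invariant projective structure on $S^1$. The element $f_0$ is also a contraction in the second structure, and $\Gamma$ is not solvable. So, by Lemma~\ref{develop}, $\rho_2$ is $C^3$ conjugate to an action by a subgroup of some $G_{k'}$.

The element $f_0$ has exactly $2k$ fixed points under $\rho_1$ and $2k'$ under $\rho_2$, so $k'=k$. The subgroup is discrete, because this is a $C^0$ property of the action. It is cocompact, because $H^2(\Gamma;\RR)\neq0$.
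\end{proof}

\section{Topological invariance: proofs of Theorems~\ref{A} and~\ref{C}}

\begin{proof}[Proof of Theorem~\ref{A}]
Every class in $H_2(\Gamma;\ZZ)$ comes from a finitely generated subgroup, so we may assume that $\Gamma$ is finitely generated. By Corollary~\ref{omega},
$$\gv_\Omega(\rho_1)=\gv_{h(\Omega)}(\rho_2).$$
If $\gv_{S^1\setminus\Omega}(\rho_1)$ and $\gv_{S^1\setminus h(\Omega)}(\rho_2)$ both vanish, the proof is complete.

Otherwise, apply Theorem~\ref{D} to $h$ or to $h^{-1}$. Both actions are then Fuchsian of the same degree $k$. Corollary~\ref{omega} also shows that $\gv$ is invariant under $C^3$ conjugacy, so we may assume that both actions take values in $G_k$.

The cocycle that defines $\gv$ is continuous on $G_k$. The second continuous cohomology of $G_k$ with real coefficients is one-dimensional, and is spanned by the real Euler class $\operatorname{eu}$ (van Est's theorem, see \cite{BW}). Hence $\gv(\rho_i)=\lambda_k\operatorname{eu}(\rho_i)$ for $i=1,2$, where $\lambda_k$ depends only on $k$. The Euler class is invariant under orientation preserving topological conjugacy, so $\gv(\rho_1)=\gv(\rho_2)$.
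\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By minimality, the open invariant set $\Omega$ is either the whole circle or empty. In the first case, $h$ is a $C^1$ diffeomorphism. In the second case, $\gv_{S^1\setminus\Omega}(\rho_1)=\gv(\rho_1)\ne0$, and Theorem~\ref{D} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFK} S. Alvarez, D. Filimonov, V. Kleptsyn, D. Malicet, C. Meni\~no Cot\'on, A. Navas and M. Triestino, \emph{Groups with infinitely many ends acting analytically on the circle}, J. Topol. 12 (2019).

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{Bo} R. Bott, \emph{On the characteristic classes of groups of diffeomorphisms}, Enseign. Math. 23 (1977).

\bibitem{BPP} P. Brand\~ao, J. Palis and V. Pinheiro, \emph{On the finiteness of attractors for piecewise $C^2$ maps of the interval}, arXiv:1506.00276.

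\bibitem{De} B. Deroin, \emph{Locally discrete expanding groups of analytic diffeomorphisms of the circle}, J. Topol. 13 (2020).

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{On the ergodic theory of free group actions by real-analytic circle diffeomorphisms}, Invent. Math. 212 (2018).

\bibitem{ER} A. Eskif and J. Rebelo, \emph{Global rigidity of conjugations for locally non-discrete subgroups of $\Diff^\omega(S^1)$}, J. Mod. Dyn. 15 (2019).

\bibitem{Gh87} \'E. Ghys, \emph{Sur l'invariance topologique de la classe de Godbillon--Vey}, Ann. Inst. Fourier 37 (1987).

\bibitem{Gh89} \'E. Ghys, \emph{L'invariant de Godbillon--Vey}, S\'eminaire Bourbaki, Ast\'erisque 177--178 (1989).

\bibitem{Gh93} \'E. Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES 78 (1993).

\bibitem{GV} C. Godbillon and J. Vey, \emph{Un invariant des feuilletages de codimension $1$}, C. R. Acad. Sci. Paris 273 (1971).

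\bibitem{HH} J. Heitsch and S. Hurder, \emph{Secondary classes, Weil measures and the geometry of foliations}, J. Differential Geom. 20 (1984).

\bibitem{HK87} S. Hurder and A. Katok, \emph{Ergodic theory and Weil measures for foliations}, Ann. of Math. 126 (1987).

\bibitem{HK90} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

\bibitem{Ra} G. Raby, \emph{Invariance des classes de Godbillon--Vey par $C^1$-diff\'eomorphismes}, Ann. Inst. Fourier 38 (1988).

\bibitem{SS} M. Shub and D. Sullivan, \emph{Expanding endomorphisms of the circle revisited}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem{Th} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. 78 (1972).

\end{thebibliography}

\end{document}
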